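\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Growth rates, Euclidean buildings and triangles of groups]{Exponential growth rates of groups acting on Euclidean buildings and of triangles of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group acting on a Euclidean building either preserves a flat or has exponential growth rate at least $c>1$, where $c$ depends only on the Weyl group. The building may be exotic or non-discrete, and the stabilizers are arbitrary. If the stabilizers have bounded order and the group is not virtually abelian, then two words of uniformly bounded length generate a free group of rank two. As a consequence, the growth gap for amalgamated products has an analogue in dimension two: apart from the Euclidean reflection tessellations, non-spherical triangles of groups have uniform exponential growth, with one constant for all of them.
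\end{abstract}

\maketitle

\section{Introduction}

For a group $G$ with a finite generating set $S$, write $|g|_S$ for the word length of $g\in G$ and $F_{G,S}(n)$ for the number of elements of length at most $n$. The \emph{exponential growth rate} of $(G,S)$ and the \emph{minimal growth rate} of $G$ are
$$\omega(G,S)=\lim_{n\to\infty}F_{G,S}(n)^{1/n}\quad\text{and}\quad \Omega(G)=\inf_S\omega(G,S).$$
One says that $G$ has \emph{uniform exponential growth} when $\Omega(G)>1$.

Exponential growth need not be uniform \cite{Wilson}, even for acylindrically hyperbolic groups \cite{SS}. For groups acting on trees the situation is well understood. Bucher and de la Harpe \cite{BH} found a universal lower bound for the growth rate of an amalgamated product $A*_CB$ with $([A:C]-1)([B:C]-1)\geq2$. Mann \cite{Mann} raised it to the real root $\alpha=1.3247\ldots$ of $z^3-z-1$, and Bucher and Talambutsa \cite{BT} showed that $\alpha$ is optimal. Their geometric proof uses only that the group preserves no point and no line of its tree.

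Trees are the Euclidean buildings of dimension one, and we show that the same principle holds in every dimension. Euclidean buildings are understood in the sense of Kleiner and Leeb \cite{KL}. They are complete, but need not be discrete, locally finite or thick. Actions preserve the types of segments unless stated otherwise. A \emph{flat} is an isometrically embedded Euclidean space, possibly a point.

\begin{thm}\label{thm:growth}
For every finite reflection group $W$ there is an integer $N=N(W)$ with the following property. Let $G$ be a group with a finite generating set $S$, acting on a Euclidean building with Weyl group $W$. If $G$ preserves no flat, then two elements of length at most $N$ generate a free semigroup of rank two. In particular $\Omega(G)\geq 2^{1/N}$.
\end{thm}

Free subgroups cannot be expected here, as the lamplighter group shows. They do appear when the stabilizers are small.

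\begin{thm}\label{thm:tits}
For every $W$ and $M$ there is an integer $N=N(W,M)$ with the following property. Let $G$ be a group with a finite generating set $S$, acting on a Euclidean building with Weyl group $W$ and with point stabilizers of order at most $M$. If $G$ is not virtually abelian, then two elements of length at most $N$ generate a free group of rank two.
\end{thm}

For polysimplicial buildings, both theorems hold for all cellular isometric actions, with $W$ replaced by the dimension in the constants (see the end of Section \ref{sec:tits}).

For linear groups, uniform statements of this kind are due to Eskin, Mozes and Oh \cite{EMO}, Breuillard and Gelander \cite{BG} and Breuillard \cite{Breuillard}. Their proofs are arithmetic. Breuillard and Fujiwara \cite{BF} developed a geometric approach through joint displacement. These results do not reach, for instance, the cocompact lattices of exotic $\tilde A_2$-buildings, which have no infinite linear quotient \cite{BCL}. Osajda and Przytycki \cite{OP} proved the Tits alternative for two-dimensional CAT(0) complexes, without a uniform bound on word lengths. Uniform exponential growth for CAT(0) square complexes is due to Kar and Sageev \cite{KS} and to Gupta, Jankiewicz and Ng \cite{GJN}.

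Our third result concerns complexes that are not buildings. Let $(m_1,m_2,m_3)$ be one of $(3,3,3)$, $(2,4,4)$, $(2,3,6)$. A \emph{triangle complex} of this type is a simply connected simplicial $2$-complex with vertices coloured $1,2,3$, in which adjacent vertices have different colours and the link of a vertex of colour $i$ has girth at least $2m_i$. It becomes a complete CAT(0) space when each triangle is given the Euclidean shape with angles $\pi/m_i$. Barycentric subdivisions of CAT(0) square complexes and of two-dimensional systolic complexes are examples.

\begin{thm}\label{thm:complex}
Theorems \ref{thm:growth} and \ref{thm:tits} hold for colour-preserving actions on triangle complexes. The first constant is universal, and the second depends only on $M$.
\end{thm}

The two-dimensional counterpart of an amalgamated product is a triangle of groups \cite{Stallings}. We call it \emph{non-spherical} if its Gersten--Stallings angles are at most $\pi/p,\pi/q,\pi/r$ for some positive integers with $1/p+1/q+1/r\leq1$. We call it \emph{proper} if the face group is a proper subgroup of each edge group.

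\begin{cor}\label{cor:triangle}
There is a constant $c>1$ with the following property. Let $G$ be the fundamental group of a proper non-spherical triangle of groups, and suppose that $G$ is finitely generated. Then $\Omega(G)\geq c$, unless the face group is normal and the quotient is the reflection group of a Euclidean triangle.
\end{cor}

The exceptional case plays the role of $[A:C]=[B:C]=2$. Our proofs use ultralimits and give no numerical value for the constants. Section \ref{sec:examples} shows that $c<\alpha$, and that the dependence on the dimension and on $M$ is unavoidable.

The main difficulty is to put short elements in ping-pong position without a Zariski topology. We obtain them from a random walk on an ultralimit. If the walk has positive drift, two independent long samples $a,b$ line up almost straight, and so do $a,g,b$ for \emph{every} generator $g$. A theorem of Izeki \cite{Izeki} handles zero drift. In the original building, either some pair $ab,agb$ then generates a free semigroup, or all generators fix two opposite points at infinity and the dimension drops. Our local-to-global lemma for straight sequences is in the spirit of the Morse lemma of Kapovich, Leeb and Porti \cite{KLP}, and we prove it directly.

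\section{Exponential growth rate}

Two standard facts will be used without comment. If two elements of length at most $N$ generate a free semigroup, then $\omega(G,S)\geq2^{1/N}$. A subgroup of index $i$ is generated by elements of length at most $2i-1$. The next lemma is an ultrametric version of Hata's connectedness argument for self-similar sets \cite{Hata}.

\begin{lem}\label{lem:hata}
Let $G$ act on a set containing a nonempty bounded ultrametric space $\Lambda$. Suppose that $\Lambda=u\Lambda\cup v\Lambda$, and that $u$ and $v$ are $\theta$-Lipschitz on $\Lambda$ for some $\theta<1$. Then either $u,v$ generate a free semigroup of rank two, or $\Lambda$ is a point.
\end{lem}

\begin{proof}
If $u\Lambda$ and $v\Lambda$ are disjoint, apply the Ping-Pong Lemma for semigroups. If they meet, the ultrametric inequality gives $\operatorname{diam}\Lambda\leq\theta\operatorname{diam}\Lambda$.
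\end{proof}

\section{Group actions on Euclidean buildings}

Let $W$ act on $\R^k$ with closed Weyl chamber $\C$, and let $X$ be a Euclidean building with Weyl group $W$. It is a complete CAT(0) space. We use the following facts from \cite[Sections 4 and 5.1]{KL}.

\begin{itemize}
\item[(B1)] Every segment, ray and flat lies in an apartment. The vector $y-x$, computed in an apartment, determines an element $\sigma(x,y)\in\C$ of norm $d(x,y)$. Thus segments, rays and points of $\partial X$ have a \emph{type}, which is a unit vector of $\C$. An \emph{automorphism} is an isometry preserving $\sigma$.
\item[(B2)] The angle between two segments of types $\lambda,\theta$ issuing from a point equals $\angle(w\lambda,\theta)$ for some $w\in W$.
\item[(B3)] Suppose that a line of type $\lambda$ runs from $\zeta$ to $\xi$. The union $P(\xi,\zeta)$ of all lines from $\zeta$ to $\xi$ is a subbuilding. It splits as $\R\times Y$, where $Y$ is a Euclidean building of dimension $k-1$ whose Weyl group is the stabilizer $W_\lambda$, acting on $\lambda^\perp$.
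\item[(B4)] An ultralimit of rescaled pointed Euclidean buildings with Weyl group $W$ is again such a building, and its function $\sigma$ is the limit of the rescaled functions $\sigma$.
\end{itemize}

An isometry of $P(\xi,\zeta)$ that fixes $\xi$ and preserves $\sigma$ is the product of a translation of $\R$ and an automorphism of $Y$. Indeed, the $W_\lambda$-orbit of a vector $v$ is determined by the $W$-orbits of $v+t\lambda$ for large $t$.

For $\xi\in\partial X$, let $x^\xi_t$ be the point at distance $t$ on the ray from $x$ to $\xi$, and let $b_\xi$ be a Busemann function. Put $\beta_\xi(x,y)=b_\xi(x)-b_\xi(y)$, so that $\beta_\xi(x,x_t^\xi)=t$. In any CAT(0) space the function $t\mapsto d(y,x_t^\xi)^2-t^2$ is convex, with asymptotic slope $-2\beta_\xi(x,y)$. Hence
\begin{equation}\label{eq:cat}
d(y,x^\xi_t)^2\leq d(x,y)^2-2t\beta_\xi(x,y)+t^2 .
\end{equation}

Fix a type $\lambda$. Let $\Xi_\lambda\subset\partial X$ be the set of points of type $\lambda$, and let $\lambda^*\in\C$ be the type of $-\lambda$. By (B2) and the first variation formula, the slopes of $-b_\xi$ along a segment of type $\theta$ have the form $\langle w\lambda,\theta\rangle$ when $\xi\in\Xi_\lambda$. The largest of these numbers is $\langle\lambda,\theta\rangle$, and it is realized in any apartment containing the segment. Therefore
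\begin{equation}\label{eq:dlambda}
d_\lambda(x,y):=\langle\lambda,\sigma(x,y)\rangle=\max_{\xi\in\Xi_\lambda}\beta_\xi(x,y).
\end{equation}
So $d_\lambda$ satisfies the triangle inequality, $|d_\lambda|\leq d$, and $d_{\lambda^*}(y,x)=d_\lambda(x,y)$.

Let $\kappa=\kappa(\lambda)=\kappa(\lambda^*)$ be the largest number in $(0,1]$ such that $\langle w\lambda,\lambda\rangle\leq1-\kappa$ whenever $w\lambda\neq\lambda$. Since Busemann functions are convex, the following holds along any ray of type $\lambda$.

\begin{itemize}
\item[(S)] For $\eta\in\Xi_\lambda$, the slope of $-b_\eta$ is $1$ up to some time and at most $1-\kappa$ afterwards. For $\zeta\in\Xi_{\lambda^*}$, the slope of $b_\zeta$ is at most $1-\kappa$ up to some time and $1$ afterwards. These times may be $0$ or $\infty$. Once the slope of $b_\zeta$ is $1$, the ray runs along a line coming from $\zeta$.
\end{itemize}

For $\xi,\eta\in\Xi_\lambda$, let $(\xi|\eta)_x$ be the length of the common initial segment of the rays from $x$ to $\xi$ and to $\eta$. Then $e^{-(\xi|\eta)_x}$ is an ultrametric on $\Xi_\lambda$.

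\begin{lem}\label{lem:rays}
Let $\xi,\eta\in\Xi_\lambda$.
\begin{itemize}
\item[(i)] We have $(\xi|\eta)_x\geq t-d(x_t^\xi,x_t^\eta)/\kappa$ for all $t\geq0$. Consequently $(\xi|\eta)_y\geq(\xi|\eta)_x-2d(x,y)/\kappa$.
\item[(ii)] Let $P=P(\xi,\zeta)$ be as in (B3). For each $x\in X$ there is a unique $\pi(x)\in P$ such that $x^\xi_t=\pi(x)^\xi_t$ for all $t\geq 2d(x,P)/\kappa$. The map $\pi$ is a $1$-Lipschitz retraction. Its restriction to any $P(\xi,\zeta')$ is an isometry onto $P$ that preserves $\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $r=(\xi|\eta)_x<t$. By \eqref{eq:cat}, the slope of $-b_\eta$ along the ray to $\xi$ drops below $1$ at time $r$. By (S) we get $\beta_\eta(x,x^\xi_t)\leq t-\kappa(t-r)$, whereas $\beta_\eta(x,x_t^\eta)=t$. This gives the first claim. The second follows because $d(x_t^\xi,y_t^\xi)\leq d(x,y)$, and likewise for $\eta$.

(ii) Normalize $b_\xi+b_\zeta$ to vanish on $P$. It is nonnegative, and its value at $x$ is at most $2d(x,P)$. Along the ray from $x$ to $\xi$ its slope is at most $-\kappa$ until it becomes $0$. By (S), from time $2d(x,P)/\kappa$ on, the ray runs along a line of $P$. This defines $\pi$. For large $t$ we have $d(\pi(x),\pi(y))=d(x_t^\xi,y_t^\xi)\leq d(x,y)$. On both $P$ and $P(\xi,\zeta')$ the map $x\mapsto x_t^\xi$ preserves $\sigma$. This proves the last claim, the inverse being the analogous retraction.
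\end{proof}

The restriction of $\pi$ to $P(\xi,\zeta')$ is called the \emph{perspectivity through} $\xi$.

\subsection*{Invariant flats}

Call a flat \emph{essential} for a group $H$ if $H$ preserves it and acts coboundedly on it. Any two essential flats are at finite Hausdorff distance, and hence are parallel. Recall that the union of the flats parallel to a given flat $E$ splits as $E\times Z$, with $Z$ a complete CAT(0) space.

\begin{lem}\label{lem:flat}
\begin{itemize}
\item[(i)] If a group $H$ of automorphisms of $X$ preserves a flat $E$, then a subgroup of finite index acts on $E$ by translations, and $E$ contains an essential flat for $H$.
\item[(ii)] Let $G$ act on a complete CAT(0) space. If a subgroup of finite index has an essential flat, then $G$ preserves a flat.
\end{itemize}
\end{lem}

\begin{proof}
(i) Place $E$ in an apartment. The linear part of $h\in H$ sends each vector $v$ tangent to $E$ into $Wv$. A real vector space is not a finite union of proper subspaces, so this linear part is the restriction of one element of $W$. Hence the translations form a normal subgroup of finite index. If they span $V$, then $H$ acts on $E/V$ through a finite group. A fixed point in $E/V$ gives an essential flat.

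(ii) We may take the subgroup $H$ to be normal. If $E$ is essential for $H$, then so is $gE$ for each $g\in G$. Thus $G$ preserves $E\times Z$ and has a finite orbit in $Z$. It therefore fixes a point of $Z$.
\end{proof}

\begin{lem}\label{lem:helly}
Let $S$ be a finite set of automorphisms of $X$. If every subset with at most $(k+1)^2$ elements preserves a flat, then $S$ preserves a flat.
\end{lem}

\begin{proof}
For such a subset $T$, let $e(T)$ be the dimension of the essential flats of $\langle T\rangle$. By Lemma \ref{lem:flat}(i), $e$ is monotone. Start with $T=\emptyset$, and add sets of at most $k+1$ elements as long as this increases $e$. The process stops after at most $k$ steps, so that $|T|\leq k(k+1)$. Let $E$ be essential for $\langle T\rangle$.

Let $T'\subset S$ have at most $k+1$ elements. An essential flat for $\langle T\cup T'\rangle$ contains an essential flat for $\langle T\rangle$ of the same dimension. It is therefore parallel to $E$. In particular each $s\in S$ acts on $E\times Z$. The union $C_s$ of the flats parallel to $E$ and preserved by $s$ is closed and convex, and any $k+1$ of the sets $C_s$ meet. Compact subsets of $X$ have dimension at most $k$, so by Helly's theorem \cite{Ivanov} all the $C_s$ meet.
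\end{proof}

\subsection*{Ping-Pong and free (semi-)groups}

Put $\eps=\eps(\lambda)=\kappa^2/144$. A sequence $(x_i)$ of at least three points is \emph{straight}, of type $\lambda$ and size $\ell>0$, if
$$d(x_i,x_{i+1})\leq(1+\eps)\ell\quad\text{and}\quad d_\lambda(x_i,x_{i+2})\geq(2-\eps)\ell$$
for all $i$. The reversed sequence is straight of type $\lambda^*$. In the proofs we rescale so that $\ell=1$. Set
$$U(x,y)=\{\xi\in\Xi_\lambda \mid \beta_\xi(x,y)\geq(1-2\eps)\ell\}.$$

\begin{lem}\label{lem:nest}
\begin{itemize}
\item[(i)] Let $d(x,y)\leq(1+\eps)\ell$ and $\xi,\eta\in U(x,y)$. Then $d(x^\xi_\ell,y)\leq\kappa\ell/4$ and $(\xi|\eta)_x\geq(\xi|\eta)_y+\ell/2$.
\item[(ii)] If $(x,y,z)$ is straight, then $\emptyset\neq U(y,z)\subset U(x,y)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By \eqref{eq:cat} we have $d(x_1^\xi,y)^2\leq6\eps+\eps^2\leq9\eps=(\kappa/4)^2$. Let $\xi\ne\eta$ and $r=(\xi|\eta)_y$. Both $x^\xi_{1+r}$ and $x^\eta_{1+r}$ lie within $\kappa/4$ of $y_r^\xi=y_r^\eta$. Now apply Lemma \ref{lem:rays}(i).

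(ii) By \eqref{eq:dlambda} there is $\xi\in\Xi_\lambda$ with $\beta_\xi(x,z)\geq2-\eps$. Since both steps have length at most $1+\eps$, the point $\xi$ lies in $U(x,y)\cap U(y,z)$.

Let $\eta\in U(y,z)$. By (i), the rays from $y$ to $\xi$ and to $\eta$ share the point $p=y^\xi_{1/2}=y^\eta_{1/2}$. Choose $\zeta\in\Xi_{\lambda^*}$ with $\beta_\zeta(p,x)=d_\lambda(x,p)$. Then
$$\beta_\zeta(p,x)\geq\beta_\xi(x,p)=\beta_\xi(x,y)+\tfrac12 ,$$
and therefore
$$\beta_\zeta(p,y)\geq\beta_\zeta(p,x)-d(x,y)\geq\tfrac12-3\eps>\tfrac12(1-\kappa).$$
By (S), $b_\zeta$ has slope $1$ along the ray from $y$ to $\eta$ from time $1/2$ on. So for $t\geq1/2$,
$$d(x,y^\eta_t)\geq\beta_\zeta(y_t^\eta,x)=\beta_\zeta(p,x)+t-\tfrac12\geq\beta_\xi(x,y)+t .$$
Letting $t\to\infty$ gives $\beta_\eta(x,y)\geq\beta_\xi(x,y)$. Thus $\eta\in U(x,y)$.
\end{proof}

\begin{lem}\label{lem:limit}
Let $(x_i)$ be straight.
\begin{itemize}
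\item[(i)] We have $d(x_i,x_j)\geq|i-j|\,\ell/2$.
\item[(ii)] If the sequence is infinite to the right, then $\bigcap_iU(x_i,x_{i+1})$ is a single point, called its \emph{limit}.
\item[(iii)] If the sequence is bi-infinite, its two limits are joined by a line.
\end{itemize}
\end{lem}

\begin{proof}
(i) Any $\xi\in U(x_{j-1},x_j)$ lies in all the earlier sets. So $\beta_\xi(x_i,x_j)\geq(j-i)(1-2\eps)$ for $i<j$.

(ii) By Lemma \ref{lem:nest}, any $\xi,\eta\in U(x_i,x_{i+1})$ satisfy $(\xi|\eta)_{x_0}\geq(i+1)/2$. This gives uniqueness. It also shows that the rays from $x_0$ to points of $U(x_i,x_{i+1})$ converge, as $i\to\infty$, to a ray of type $\lambda$. Its endpoint lies in all the sets, by continuity of Busemann functions.

(iii) Let $\xi\in\Xi_\lambda$ and $\zeta\in\Xi_{\lambda^*}$ be the two limits, and let $p=(x_0)^\xi_1$. We have $d(p,x_1)\leq\kappa/4$ and $\beta_\zeta(x_1,x_0)\geq1-2\eps$. Hence $\beta_\zeta(p,x_0)>1-\kappa$, and (S) applies.
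\end{proof}

We shall produce straight sequences from two kinds of configurations. Let $o\in X$, and let $T$ be a finite set of automorphisms containing $1$. A pair $(a,b)$ of automorphisms is \emph{$T$-straight} at $o$ if, for some $\lambda$ and $\ell$ and for all $g\in T$,
\begin{equation}\label{eq:pair}
\begin{gathered}
d(o,ao),\ d(o,bo)<(1+\eps/2)\ell,\qquad d(o,go)<\eps\ell/2,\\
d_\lambda(o,agbo),\ d_\lambda(o,bao)>(2-\eps/2)\ell .
\end{gathered}
\end{equation}
A triple $(a_1,a_2,a_3)$ is \emph{straight} at $o$ if, for some $\lambda$ and $\ell$ and for all $i\neq j$,
\begin{equation}\label{eq:triple}
d(o,a_io)<(1+\eps)\ell,\qquad d_\lambda(o,a_ia_j^{-1}o),\ d_\lambda(o,a_i^{-1}a_jo)>(2-\eps)\ell .
\end{equation}
These are finitely many strict inequalities. By (B4), if they hold in an ultralimit, they hold in almost all of the approximating buildings.

\begin{prop}\label{prop:pingpong}
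\begin{itemize}
\item[(i)] Let $(a,b)$ be $T$-straight. Then $d(o,(ab)^jo)\geq j\ell$ for all $j\geq0$. Moreover, either $ab$ and $agb$ generate a free semigroup of rank two for some $g\in T$, or $T$ fixes both ends of a line of type $\lambda$.
\item[(ii)] Let $(a_1,a_2,a_3)$ be straight. Then $a_1a_2^{-1}$ and $a_1a_3^{-1}$ freely generate a free group, in which $d(o,ho)\geq|h|\,\ell/2$ for all $h$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Fix $g\in T$, and put $u=ab$ and $v=agb$. For any infinite word $w_1w_2\cdots$ in $u,v$, the sequence
$$o,\ ao,\ w_1o,\ w_1ao,\ w_1w_2o,\ \dots$$
is straight by \eqref{eq:pair}. The first claim follows from Lemma \ref{lem:limit}(i).

Let $\Lambda$ be the set of limits of these sequences. Then $\Lambda=u\Lambda\cup v\Lambda$. For $\xi,\eta\in\Lambda$ and $w\in\{u,v\}$, two applications of Lemma \ref{lem:nest}(i) give
$$(w\xi|w\eta)_o\geq(w\xi|w\eta)_{wo}+\ell=(\xi|\eta)_o+\ell .$$
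Suppose that $u,v$ do not generate a free semigroup. By Lemma \ref{lem:hata}, $\Lambda$ is a point $\xi$. From $agb\xi=ab\xi$ we see that $g$ fixes $b\xi$. This point is the forward limit of the straight sequence
$$\dots,\ a^{-1}b^{-1}o,\ a^{-1}o,\ o,\ bo,\ bao,\ \dots,$$
which does not depend on $g$.

The inequalities \eqref{eq:pair} also hold for $b^{-1},a^{-1},g^{-1},\lambda^*$ in place of $a,b,g,\lambda$, and $u^{-1},v^{-1}$ do not generate a free semigroup either. So $g$ also fixes the backward limit. Lemma \ref{lem:limit}(iii) completes the proof.

(ii) View $a_1,a_2,a_3$ as the edges of a graph with two vertices. A nonempty reduced word $h$ in the two given elements is a loop without backtracking
$$a_{i_1}a_{i_2}^{-1}a_{i_3}a_{i_4}^{-1}\cdots,\qquad i_j\neq i_{j+1},$$
with at least $|h|$ edges. The images of $o$ under its prefixes form a straight sequence, and Lemma \ref{lem:limit}(i) applies.
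\end{proof}

\subsection*{Random walks}

Let $\Gamma$ act on $X$, and let $\mu$ be a finitely supported probability measure on $\Gamma$. Let $w_n$ be a product of $n$ independent samples of $\mu$. The \emph{drift} of $\mu$ is $\lim d(o,w_no)/n$. It exists and is constant almost surely.

\begin{lem}\label{lem:walk}
Suppose that $\mu$ has positive drift, and let $o\in X$. If the support $T$ of $\mu$ contains $1$, then $\Gamma$ contains a $T$-straight pair at $o$. If $\mu$ is symmetric, then $\Gamma$ contains a straight triple at $o$.
\end{lem}

\begin{proof}
Apply Kingman's subadditive ergodic theorem to $d_\theta$ for $k$ linearly independent types $\theta$. It shows that $\sigma(o,w_no)/n$ converges almost surely to a constant vector $v\in\C$, whose norm is the drift. Put $\lambda=v/|v|$ and $\ell=n|v|$.

Let $a,b$ be independent copies of $w_n$. Then $ba$ has the law of $w_{2n}$. The element $agb$ has the law of $w_{2n+1}$ conditioned on its middle step being $g$. This event has probability $\mu(g)>0$, independently of $n$. Hence \eqref{eq:pair} holds with probability tending to $1$.

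If $\mu$ is symmetric, let $a_1,a_2,a_3$ be independent copies of $w_n$. All the products in \eqref{eq:triple} have the law of $w_{2n}$, and we conclude in the same way.
\end{proof}

We need the following result. It applies to $X$, which has finite telescopic dimension by (B4).

\begin{thm}[Izeki \cite{Izeki}]\label{thm:izeki}
Let a finitely generated group $\Gamma$ act isometrically on a complete CAT(0) space of finite telescopic dimension, fixing no point at infinity. Let $\mu$ be a symmetric probability measure whose support is finite and generates $\Gamma$. If the drift of $\mu$ is zero, then $\Gamma$ preserves a flat.
\end{thm}

For a group acting on $X$ with a given finite generating set $S$, put
$$D(x)=\max_{s\in S}d(x,sx).$$

\begin{prop}\label{prop:drift}
Let $\Gamma=\langle S\rangle$ act on $X$ with $\inf D>0$. Then some subgroup of finite index has a finite generating set $T\ni1$ that is the support of a measure with positive drift.
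\end{prop}

\begin{proof}
We use induction on $k$, the case $k=0$ being vacuous. Note first that the conclusion holds if a subgroup of finite index admits an equivariant $1$-Lipschitz map, from an invariant subset of $X$, to a Euclidean space on which it acts nontrivially by translations. Indeed, we can then choose the measure so that the mean translation is nonzero.

Suppose that $\Gamma$ fixes no point of $\partial X$. By Theorem \ref{thm:izeki}, either the uniform measure on $S\cup S^{-1}\cup\{1\}$ has positive drift, or $\Gamma$ preserves a flat. In the second case a subgroup of finite index acts on the flat by translations, by Lemma \ref{lem:flat}(i). These are not all trivial, since $\Gamma$ has no fixed point.

Suppose now that $\Gamma$ fixes $\xi\in\partial X$. Choose $P=P(\xi,\zeta)=\R\times Y$, with retraction $\pi$. The point $\pi(x)$ depends only on the tail of the parametrized ray $t\mapsto x^\xi_t$. Hence $\tilde g=\pi\circ g|_P$ defines an action of $\Gamma$ on $P$ for which $\pi$ is equivariant. By Lemma \ref{lem:rays}(ii), it acts by translations on $\R$ and by automorphisms on $Y$. If the action on $\R$ is nontrivial, we are done.

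Otherwise, note that $d(p,\tilde sp)=d(p^\xi_t,sp^\xi_t)$ for $p\in P$, $s\in S$ and large $t$. So the displacement function on $Y$ is bounded below by $\inf D>0$. The induction hypothesis gives a measure with positive drift on $Y$. Its drift on $X$ is positive, since $X\to Y$ is equivariant and $1$-Lipschitz.
\end{proof}

From now on we fix a nonprincipal ultrafilter on $\mathbb N$. Limits, the symbol $O(\cdot)$ and the words ``almost all $n$'' refer to it.

\begin{prop}\label{prop:min}
There is a constant $R=R(W,|S|)$ such that, for every action of $\langle S\rangle$ on $X$ and every $x\in X$, some $x'\in X$ satisfies
$$d(x,x')\leq R\,D(x)\quad\text{and}\quad D(x')\leq R\inf D .$$
In particular, there is a fixed point if $\inf D=0$.
\end{prop}

\begin{proof}
Call $x$ \emph{$r$-stable} if $D(y)>D(x)/2$ whenever $d(x,y)\leq rD(x)$. We claim that, for some $r=r(W,|S|)$, every $r$-stable point satisfies $D(x)\leq r\inf D$.

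If not, there are actions of the free group $\F$ on $S$ on buildings $X_n$, with displacement functions $D_n$, and $n$-stable points $x_n$ with $D_n(x_n)>n\inf D_n$. The group $\F$ acts on the ultralimit of $(X_n,d/D_n(x_n),x_n)$, and there $\inf D\geq1/2$. Proposition \ref{prop:drift} and Lemma \ref{lem:walk} provide $a,b\in\F$ that form a $\{1\}$-straight pair at the base point, of some size $\ell$. For almost all $n$ this pair is $\{1\}$-straight at $x_n$, of size $\ell D_n(x_n)$. By Proposition \ref{prop:pingpong}(i), $ab$ moves every point of $X_n$ by at least $\ell D_n(x_n)$. Thus $\ell D_n(x_n)\leq|ab|_S\inf D_n$, a contradiction.

Now start at any point $x$. As long as the current point $y$ is not $r$-stable, move a distance at most $rD(y)$ so as to halve $D$. The total distance travelled is at most $2rD(x)$. The process either stops at an $r$-stable point or converges to a fixed point. Take $R=2r$.
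\end{proof}

\section{Proof of Theorem \ref{thm:growth}}

We argue by induction on the dimension $k$. For $k=0$ there is nothing to prove.

Suppose that the theorem fails for $W$. Then for each $n$ there is a group $G_n=\langle S_n\rangle$ acting on a building $X_n$ with Weyl group $W$, such that $G_n$ preserves no flat and no two elements of length at most $n$ generate a free semigroup. By Lemma \ref{lem:helly} we may pass to subgroups and assume that $|S_n|\leq(k+1)^2$. So all the $G_n$ are quotients of one free group $\F$ of finite rank, whose basis is mapped onto $S_n$.

Since $G_n$ fixes no point, Proposition \ref{prop:min} shows that $L_n=\inf D_n$ is positive. Choose $o_n$ with $D_n(o_n)\leq2L_n$. Then $\F$ acts on the ultralimit of $(X_n,d/L_n,o_n)$ with $\inf D\geq1$. By Proposition \ref{prop:drift} and Lemma \ref{lem:walk}, there are a subgroup $\F_0$ of finite index, a finite generating set $T\ni1$ of $\F_0$, and a pair $a,b\in\F_0$ that is $T$-straight at the base point, of some type $\lambda$. For almost all $n$, the pair $(a,b)$ is $T$-straight at $o_n$.

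The words $ab$ and $agb$, for $g\in T$, do not depend on $n$. So for large $n$ no pair $ab,agb$ generates a free semigroup in $G_n$. By Proposition \ref{prop:pingpong}(i), for almost all $n$ the group $\F_0$ fixes both ends of a line of type $\lambda$ in $X_n$. It therefore acts on the parallel set $\R\times Y_n$, where $Y_n$ has dimension $k-1$ and Weyl group $W_\lambda$.

The words of length at most $N(W_\lambda)$ in $T$ do not depend on $n$ either. For large $n$, no two of them generate a free semigroup in $G_n$, nor therefore in $\operatorname{Aut}(Y_n)$. By the induction hypothesis $\F_0$ preserves a flat $E_n\subset Y_n$, and hence the flat $\R\times E_n\subset X_n$. By Lemma \ref{lem:flat}, $G_n$ preserves a flat. This is a contradiction. \qed

\section{Proof of Theorem \ref{thm:tits}}\label{sec:tits}

There is a new difficulty here. A group may fix a point at infinity of the ultralimit without fixing any point at infinity of the $X_n$. We show that it still induces actions on buildings of smaller dimension, and that these are exact on the relevant scale.

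Let a free group $\F$ of finite rank act on buildings $X_n$ with Weyl group $W$. Let $o_n\in X_n$ and $L_n>0$ satisfy $d(o_n,go_n)=O(L_n)$ for every $g\in\F$. Call a sequence $p_n\in X_n$ \emph{near} if $d(o_n,p_n)=O(L_n)$.

\begin{prop}\label{prop:scales}
One of the following holds.
\begin{itemize}
\item[(a)] There are a subgroup $K\leq\F$ of rank two, a near sequence $p_n$, and numbers $\ell_n>0$ and $\delta>0$ such that
$$\delta|h|\leq\lim d(p_n,hp_n)/\ell_n<\infty\quad\text{for all }h\in K,$$
where $|h|$ is the length in a basis of $K$.
\item[(b)] There is a subgroup $\F_0$ of finite index such that each finitely generated subgroup of $[\F_0,\F_0]$ fixes $p_n$ for almost all $n$, for some near sequence $p_n$.
\end{itemize}
\end{prop}

\begin{proof}
We use induction on $k$. For $k=0$, (b) holds.

\emph{Step 1: a fixed point at infinity in the limit.} By Proposition \ref{prop:min} there is a near sequence $o_n'$ with $D_n(o'_n)\leq R\inf D_n$. If $D_n(o_n')=0$ for almost all $n$, then (b) holds. Otherwise replace $o_n,L_n$ by $o_n',D_n(o_n')$. This can only shrink the class of near sequences. Now $\F$ has no fixed point in the ultralimit $X_\infty$ of $(X_n,d/L_n,o_n)$.

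If the simple random walk has positive drift on $X_\infty$, then Lemma \ref{lem:walk} and Proposition \ref{prop:pingpong}(ii) give (a). If not, Theorem \ref{thm:izeki} and Lemma \ref{lem:flat}(i) show that a subgroup of finite index fixes a point $\xi\in\partial X_\infty$. It suffices to treat this subgroup, so we assume that $\F$ fixes $\xi$.

\emph{Step 2: commuting with a flow.} Let $\lambda$ be the type of $\xi$. By a diagonal argument, the ray from the base point to $\xi$ is a limit of segments issuing from $o_n$. Adjusting these segments inside apartments, we find $\xi_n\in\partial X_n$ of type $\lambda$ such that the rays from $o_n$ to $\xi_n$ converge to it. For $g\in\F$, the rays from $o_n$ to $g\xi_n$ converge to the same ray, because $g\xi=\xi$. Lemma \ref{lem:rays}(i) then gives
\begin{equation}\label{eq:long}
(\xi_n|g\xi_n)_{x_n}/L_n\longrightarrow\infty\quad\text{for every near sequence }x_n .
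\end{equation}
Write $\phi_t(x)=x_t^{\xi_n}$. It follows that, for near $x_n$, for $t_n=O(L_n)$ and for almost all $n$,
\begin{equation}\label{eq:flow}
g\,\phi_{t_n}(x_n)=\phi_{t_n}(gx_n).
\end{equation}

\emph{Step 3: actions in smaller dimension.} Extend the ray from $o_n$ to $\xi_n$ to a line, with other end $\zeta_n$. Let $P_n=P(\xi_n,\zeta_n)=\R\times Y_n$, with retraction $\pi_n$. Let $s$ belong to a basis of $\F$. By \eqref{eq:long}, for almost all $n$ the rays from $o_n$ to $\xi_n$ and to $s\xi_n$ start together. So $s\xi_n$ is joined to $\zeta_n$ by a line. Define $\tilde s\colon P_n\to P_n$ as the composition
$$P(\xi_n,\zeta_n)\xrightarrow{\ s\ }P(s\xi_n,s\zeta_n)\longrightarrow P(s\xi_n,\zeta_n)\longrightarrow P(\xi_n,\zeta_n),$$
where the last two maps are the perspectivities through $s\xi_n$ and through $\zeta_n$. Since $\F$ is free, we obtain an action $g\mapsto\tilde g$ on $P_n$. It acts by translations on $\R$ and by automorphisms on $Y_n$. We claim that, for $g\in\F$, for near $x_n$ and for almost all $n$,
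\begin{equation}\label{eq:equiv}
\pi_n(gx_n)=\tilde g\,\pi_n(x_n).
\end{equation}

First let $g=s$ and $x_n\in P_n$. Let $\gamma$ be the line of $P_n$, parametrized towards $\xi_n$, with $\gamma(0)=\pi_n(sx_n)$. By Lemma \ref{lem:rays}(ii), the ray from $sx_n$ to $\xi_n$ agrees with $\gamma$ from some positive time $t=O(L_n)$ on. By \eqref{eq:long}, it agrees with the ray from $sx_n$ to $s\xi_n$ up to time $2t$. Follow $\gamma$ until time $t$, and the ray to $s\xi_n$ afterwards. This gives a line from $\zeta_n$ to $s\xi_n$. Hence the first perspectivity sends $sx_n$ to $\gamma(0)$, and the second fixes $\gamma(0)$. So $\tilde sx_n=\pi_n(sx_n)$.

For a general near sequence $x_n$, we have $\phi_t(x_n)=\phi_t(\pi_nx_n)$ for some $t=O(L_n)$. By \eqref{eq:flow} we get $\phi_t(sx_n)=\phi_t(s\pi_nx_n)$, and hence $\pi_n(sx_n)=\pi_n(s\pi_nx_n)=\tilde s\pi_n(x_n)$. Applying this to $s^{-1}x_n$ gives \eqref{eq:equiv} for $s^{-1}$. The claim follows by induction on the length of $g$.

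Now let $q_n\in P_n$ be near, and let $g\in\F$. For every sufficiently large constant $C$, put $p_n=\phi_{CL_n}(q_n)$. By \eqref{eq:flow}, Lemma \ref{lem:rays}(ii) and \eqref{eq:equiv}, we have $gp_n=\phi_{CL_n}(\tilde gq_n)$. Thus, for almost all $n$,
\begin{equation}\label{eq:exact}
d(p_n,gp_n)=d(q_n,\tilde gq_n).
\end{equation}
Moreover, for any fixed $C$ and any $h\in\F$, \eqref{eq:equiv} gives, for almost all $n$,
\begin{equation}\label{eq:lower}
d(p_n,hp_n)\geq d(p_n,\tilde hp_n)=d(q_n,\tilde hq_n).
\end{equation}

\emph{Step 4: induction.} Apply the induction hypothesis to the actions on $Y_n$, with the same $L_n$ and with the images of $o_n$ as base points. This is allowed by \eqref{eq:equiv}. Identify $Y_n$ with the cross-section of $P_n$ through $o_n$. Elements of $[\F,\F]$ act trivially on the factor $\R$, so they preserve this cross-section.

If (b) holds for the $Y_n$, apply \eqref{eq:exact} to the generators of a finitely generated subgroup of $[\F_0,\F_0]$ and to its fixed sequence $q_n$. This gives (b) for the $X_n$.

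Suppose that (a) holds for the $Y_n$, with a subgroup $K$ and a sequence $q_n$. Finitely generated subgroups of free groups are undistorted, so we may replace $K$ by a subgroup of rank two of $[K,K]$. Choose $C$ so that \eqref{eq:exact} holds for its two generators. This gives the finiteness in (a) for the $X_n$, and \eqref{eq:lower} gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tits}]
Suppose that the theorem fails for $W$ and $M$. Let $(G_n,S_n,X_n)$ be counterexamples in which no two elements of length at most $n$ generate a free group of rank two.

If $G_n$ preserved a flat, then by Lemma \ref{lem:flat}(i) a subgroup of finite index would act on it by translations, with finite kernel. Being finitely generated and finite-by-abelian, this subgroup would be virtually abelian. So $G_n$ preserves no flat. By Theorem \ref{thm:growth}, there are $u_n,v_n\in G_n$ of length at most $N(W)$ that generate a free semigroup. Let $\F=\langle u,v\rangle$ be free, and let it act on $X_n$ through $u\mapsto u_n$, $v\mapsto v_n$. Take any $o_n$, put $L_n=D_n(o_n)+1$, and apply Proposition \ref{prop:scales}.

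In case (a), the simple random walk on $K$ has positive drift on the ultralimit of $(X_n,d/\ell_n,p_n)$. By Lemma \ref{lem:walk}, $K$ contains a triple that is straight at the base point. It is straight at $p_n$ for almost all $n$. By Proposition \ref{prop:pingpong}(ii), two fixed words in $u_n,v_n$ then generate a free group of rank two for almost all $n$. This is a contradiction.

In case (b), choose $m\geq1$ with $u^m,v^m\in\F_0$. For almost all $n$, the $M+1$ commutators
$$u_n^{mj}v_n^mu_n^{-mj}v_n^{-m},\qquad 0\leq j\leq M,$$
fix a common point. They are distinct, because the positive words $u_n^{mj}v_n^mu_n^{m(M-j)}$ are distinct. This contradicts the bound on the stabilizers.
\end{proof}

For polysimplicial buildings of dimension $k$, only finitely many Weyl groups occur. A group of cellular isometries permutes the $k$ nodes of the Coxeter diagram of $W$, so a subgroup of index at most $k!$ preserves types. Apply the theorems to this subgroup and use Lemma \ref{lem:flat}. We obtain both theorems for arbitrary cellular isometric actions, with constants $N(k)$ and $N(k,M)$.

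\section{Proof of Theorem \ref{thm:complex}}

We embed a triangle complex in a building by an equivariant version of the free construction of generalized polygons. For related free constructions of buildings, see \cite{Ronan,BK}. The embedding need not be isometric, but it controls stabilizers.

\begin{lem}\label{lem:complete}
Let $G$ act on a triangle complex $X$, preserving colours. Then $X$ embeds equivariantly in a two-dimensional Euclidean building $\hat X$ of the same type, in such a way that the stabilizer of each point of $\hat X$ fixes a point of $X$.
\end{lem}

\begin{proof}
Enlarge $X$ by performing all the following gluings simultaneously.
\begin{itemize}
\item[(1)] Glue a new triangle along each edge.
\item[(2)] Let $x$ be a vertex of colour $i$, and put $m=m_i$. Consider an unordered pair of edges $e,e'$ at $x$ whose distance in the link is greater than $m$, possibly infinite, and whose colours allow a path of length $m-1$ between them. For each such pair, glue along $e\cup e'$ a fan of $m-1$ triangles with apex $x$.
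\end{itemize}
Each new disc is attached along an arc, so the complex remains simply connected. The links of the new vertices are paths. The link of an old vertex $x$ acquires hanging edges, and one path of length $m-1$ for each fan with apex $x$.

We check that this link still has girth at least $2m$. A cycle using one new path has length at least $(m-1)+(m+1)$. Two new paths have different pairs of endpoints, so a cycle using exactly two has length greater than $2m-2$. This length is even, and hence at least $2m$. A cycle using three or more new paths has length at least $3(m-1)$, which suffices for $m\geq3$. For $m=2$ the link is bipartite without multiple edges. So the enlarged complex is CAT(0), and is again a triangle complex.

Repeat the construction, and let $\hat X$ be the union. Each link of colour $i$ is now a bipartite graph of girth at least $2m_i$ in which all valences are infinite. Its diameter is at most $m_i$. Indeed, if two vertices were further apart, then after possibly replacing one by a neighbour we would have a pair to which (2) applies. So the links are generalized $m_i$-gons. Since $\hat X$ is simply connected, it is a building by Tits's local criterion \cite{Tits}.

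All the steps are equivariant. A group fixing a point created at some step preserves the disc containing that point. It therefore fixes a vertex of the preceding complex. Induction on the steps proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Only three Weyl groups occur for $\hat X$. A bound on the orders of the stabilizers passes from $X$ to $\hat X$, so Theorem \ref{thm:tits} applies directly.

For Theorem \ref{thm:growth}, we must show that if $G$ preserves a flat in $\hat X$, then it preserves one in $X$. Let $K$ be the kernel of the action on the flat in $\hat X$. By Lemma \ref{lem:flat}(i), $G/K$ is virtually abelian. By Lemma \ref{lem:complete}, the fixed set $X^K$ is nonempty, and it is closed, convex and $G$-invariant. Simplicial isometries of $X$ are semisimple \cite{Bridson}, so $G/K$ acts on $X^K$ by semisimple isometries. A finitely generated abelian group of semisimple isometries acts by translations on some flat \cite[II.7.20]{BrH}, and so has an essential flat. Lemma \ref{lem:flat}(ii) completes the proof.
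\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:triangle}]
Up to order, the triple $(p,q,r)$ dominates one of $(3,3,3)$, $(2,4,4)$, $(2,3,6)$. By the Gersten--Stallings theorem \cite{Stallings}, $G$ acts on a triangle complex $X$ of this type, with a triangle as strict fundamental domain and with the given groups as stabilizers. If $G$ preserves no flat, Theorem \ref{thm:complex} applies.

Suppose that $G$ preserves a flat $E$. The convex function $d(\cdot,E)$ is bounded, by cocompactness. Every edge lies in at least two triangles, so every segment extends to a line \cite[II.5.10]{BrH}. A bounded convex function on a line is constant, and therefore $X=E$. Thus $X$ is the Euclidean plane tessellated by triangles with angles $\pi/m_i$. The face group is the kernel of the action, and the quotient is the reflection group of the tessellation.
\end{proof}

\section{Examples}\label{sec:examples}

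The reflection group of the hyperbolic triangle with angles $\pi/2,\pi/3,\pi/7$ is the fundamental group of a proper non-spherical triangle of groups. Its growth rate with respect to the three reflections is Lehmer's number $1.17628\ldots$ (see \cite{Hironaka}). So the constant of Corollary \ref{cor:triangle} is smaller than the sharp constant $\alpha$ for amalgamated products. We do not know its optimal value.

Next we show that the growth bound must depend on the dimension. The groups are those of Grigorchuk and de la Harpe \cite{GH}, and the estimate follows Bartholdi's method of weights \cite{Bartholdi}.

\begin{prop}
For $k=2^n$ there is a group $\Gamma_n$, not virtually abelian, that acts with finite stabilizers on a product of $k$ trees and satisfies $\Omega(\Gamma_n)\leq2^{k^{-1/4}}$.
\end{prop}

\begin{proof}
Let $\Gamma=C_2*(C_2\times C_2)$, with factors $\{1,a\}$ and $\{1,b_1,b_2,b_3\}$. Define a homomorphism $\psi\colon\Gamma\to(\Gamma\times\Gamma)\rtimes C_2$ by sending $a$ to the exchange of the two factors and setting
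$$\psi(b_3)=(a,b_2),\qquad\psi(b_2)=(a,b_1),\qquad\psi(b_1)=(1,b_3).$$
Iterating $n$ times gives a homomorphism $\Gamma\to\Gamma^k\rtimes\operatorname{Sym}(k)$. Its image $\Gamma_n$ acts with finite stabilizers on the product of $k$ copies of the Bass--Serre tree of $\Gamma$. The stabilizer of the first factor maps onto $\Gamma$, so $\Gamma_n$ is not virtually abelian.

Give $a$ the weight $3$ and $b_i$ the weight $i$, and let $\|g\|$ be the weight of the normal form of $g$. The syllables $ab_3,ab_2,ab_1$ have weights $6,5,4$. They contribute $5,4,3$ to the total weight of the two coordinates of $\psi(g)$. So this total is at most $\frac56(\|g\|+3)$. After $n$ steps, the total weight of the $k$ coordinates is at most $(5/6)^n\|g\|+C_n$, where $C_n$ depends only on $n$.

Since $(4/5)^4+(4/5)^5+(4/5)^6<1$, the sum $\sum_{g\in\Gamma}(4/5)^{\|g\|}$ is finite. Hence the number of $k$-tuples of total weight at most $t$ is at most $C_n'(5/4)^t$. Each generator has weight at most $3$, so
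$$\Omega(\Gamma_n)\leq(5/4)^{3(5/6)^n}\leq2^{(5/6)^n}\leq2^{k^{-1/4}}.\qedhere$$
\end{proof}

Finally, the constant of Theorem \ref{thm:tits} must depend on $M$, already for trees. The group
$$H_n=\langle x,t\mid x^2=1,\ [x,t^ixt^{-i}]=1\text{ for }1\leq i\leq n\rangle$$
is an HNN extension of $C_2^{\,n+1}$ over $C_2^{\,n}$. It is not virtually abelian, and it acts on a tree with stabilizers of order at most $M=2^{n+1}$. If $u$ and $v$ have length at most $n/2$, then $[u,v]$ is a product of elements $t^ixt^{-i}$ with $i$ in an interval of length $n$. So $[u,v]^2=1$, and $u,v$ are not a basis of a free group. The constant therefore grows at least like $\frac12\log_2M$.

\end{document}
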